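\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{main}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Oc}{\mathbb O}
\newcommand{\Sp}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\OP}{\mathbb{OP}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fl}{\mathfrak l}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Fatness and the tangent bundle of the base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The Hopf fibrations, and most homogeneous spaces of positive curvature,
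come with Riemannian submersions whose fibers are totally geodesic.
Weinstein \cite{We} called such a submersion {\it fat} if every plane
spanned by a horizontal and a vertical vector has positive curvature. The
homogeneous fat bundles were classified by B\'erard-Bergery \cite{BB}, and
\cite{Zi} surveys the subject. In this paper all bases and fibers are
closed, connected and of positive dimension.

A fat bundle has the form $G/H\to P/H\to B$, where $P$ is a
$G$--principal bundle with a connection whose curvature $\Omega$ makes
$\la\Omega,y\ra$ nondegenerate for all $0\ne y\in\fh^\perp$. Weinstein
deduced that certain characteristic numbers of $P$ do not vanish, and
Florit and Ziller \cite{FZ} computed these numbers for the classical
groups. Since these obstructions are inequalities, many bundles satisfy
them. For instance, they exclude only special families of
$\Sp^7$--bundles over $\Sp^8$, and whether the Hopf bundle is the only fat
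one is stated in \cite{FZ} as an open problem. For $\Sp^3$--bundles over
$\Sp^4$ the corresponding uniqueness is a theorem of Derdzi\'nski and
Rigas \cite{DR}.

Our purpose is to show that fatness also imposes {\it equations}, which
involve the tangent bundle of the base. They solve this problem and lead
to a classification of all fat bundles over spheres.

\medskip

Define polynomials $\kappa_k$ of degree $4k$ in the Pontrjagin classes by
$$
1+\kappa_1+\kappa_2+\cdots=(1-p_1+p_2-\cdots)^{1/2},
$$
so that $\kappa_1=-p_1/2$ and $\kappa_2=(4p_2-p_1^2)/8$. Our first result
restricts the base, whatever the characteristic classes of $P$ may be.

\begin{main}\label{t:base}
Let $G/H\to M\to B$ be a fat bundle with $G$ compact and connected. Assume
that $H$ is not transitive on the lines in $\fh^\perp$ and that $G/H$ is
not covered by $\Sp^3$. Then $\dim B=4k$ and, with the orientation defined
by the curvature,
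\begin{enumerate}
\item[a)] $\chi(B)=\kappa_k[B]$;
\item[b)] $TB\otimes\C$ is divisible by $2$ in $K(B)$.
\end{enumerate}
This applies to every fat principal bundle whose group has rank $r\ge2$,
and in that case $TB\otimes\C$ is divisible by $2^{[r/2]}$.
\end{main}

The Hopf bundles over $\Sp^8$ and $\Sp^4$ show that neither exception can
be removed.

\begin{cor}\label{c:cross}
Let $B$ be a simply connected compact rank one symmetric space. The fiber
of a fat bundle over $B$ is a circle, a rank one symmetric space, or is
covered by $\Sp^3$. The group of a fat principal bundle over $B$ is $S^1$,
$SU(2)$ or $SO(3)$.
\end{cor}

Weinstein invariants cannot give this. Indeed, let $G$ be semisimple and
let $\xi\in\fg$ generate a circle which projects nontrivially to each
simple factor. For $m$ even, extend the Hopf bundle over $\CP^m$ to $G$
along this circle. Up to a nonzero factor, its Weinstein invariants are
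$\int_G\la Ad_gy,\xi\ra^m\,dg$, and these are positive for all $y\neq0$.

For fat $T^n$--bundles over $B^{2m}$, Theorem 1 of \cite{FZ} gives
$b_{2i}\ge n$ for $0<i<m$. In half of the possible dimensions the bound in
the middle degree can be doubled.

\begin{cor}\label{c:betti}
If $T^n\to P\to B^{2m}$ is fat, $n\ge2$ and $2m\equiv4\bmod 8$, then
$b_m(B)\ge2n$. In dimension four this is sharp for both possible values
$n=2,3$.
\end{cor}

Real sphere bundles are among the exceptions in Theorem~\ref{t:base}. For
$\Sp^7$--bundles over an $8$--manifold the equations determine the bundle.

\begin{main}\label{t:spinor}
Let $E$ be a vector bundle of rank $8$ over $B^8$ whose sphere bundle
admits a fat connection metric. Then $B$ is spin, and $E$ is isomorphic to
one of its two half-spinor bundles.
\end{main}

Conversely, both half-spinor bundles are fat when $B$ is spin and has
constant nonzero curvature. Combining the two theorems we obtain the
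following, with no assumption on the fiber or on the structure group.

\begin{main}\label{t:spheres}
Up to fiber preserving diffeomorphism, the fat bundles over spheres are
$$
\Sp^3/\Z_j\to\Sp^2,\qquad \Sp^7/L\to\Sp^4,\qquad
\Sp^{15}\to\Sp^8,\qquad \RP^{15}\to\Sp^8,
$$
where $j\ge1$, $L$ is a proper closed subgroup of $Sp(1)$, and the
projections are induced by the Hopf maps. In particular, the Hopf bundle
is the only fat $\Sp^7$--bundle over $\Sp^8$.
\end{main}

Sphere bundles over $\CP^2$ and the unit tangent bundle of $\CP^4$ are
also examined in \cite{FZ}. We show that $\CP^2$, the base of the fat
$\Sp^2$--bundle $SU(3)/T^2$, is exceptional.

\begin{main}\label{t:cp}
If $m\ne2$, no fat bundle over $\CP^m$ has a simply connected fiber.
\end{main}

We do not decide whether a nonabelian group of rank at least two can be
the group of a fat principal bundle over some other closed manifold, nor
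do we complete the classification over $\CP^2$.

The idea of comparing a fat bundle with the tangent bundle of its base
comes from the four dimensional case in \cite{DR}. The complex structures
we use are those of the symplectic twistor spaces of Reznikov \cite{Re}
and of Fine and Panov \cite{FP}, who compute their Chern classes for
$SO(3)$--bundles over $4$--manifolds. Restrictions on the fibers under
assumptions on holonomy or curvature appear in \cite{BSTW} and \cite{CG}.
The closest work to Theorem~\ref{t:cp} is \cite{GKLS}, where $K$--theory
is applied to almost quaternionic structures on complex projective spaces.
In our situation the endomorphisms given by the curvature need not
anticommute.

\medskip

Section 1 describes the complex vector bundles determined by a fat
connection. Theorem~\ref{t:base} is proved in Section 2 and its
corollaries in Section 3. Section 4 contains the proofs of
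Theorems~\ref{t:spinor} and \ref{t:cp}, and Section 5 that of
Theorem~\ref{t:spheres}. In Section 6 we observe that the reduction
conjecture, in the form quoted in \cite{FZ}, is false.

\section{Preliminaries}

The following facts can be found in \cite{We}, \cite{Zi} and Section 1 of
\cite{FZ}. Let $F\to M\to B^{2m}$ be fat, with vertical bundle
$\mathcal V$. The O'Neill tensor assigns to each $U\in\mathcal V$ a skew
symmetric endomorphism $A_U$ of the corresponding tangent space of $B$,
which is linear in $U$ and invertible for $U\neq0$. By the bound for
vector fields on spheres,
\begin{equation}\label{e:rh}
\dim F\le\rho(\dim B)-1,
\end{equation}
where $\rho((2a+1)2^{4b+c})=2^c+8b$ for $0\le c\le3$.

As structure group $G$ we may take the closure of the holonomy group,
which is connected if $B$ is simply connected, or any larger compact group
of isometries of $F$. It acts transitively, so $F=G/H$ and $M=P/H$. We may
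always assume that the action is almost effective. Fix a biinvariant
metric on $G$, and call $y\in\fg$ {\it fat} if $\Omega_y=\la\Omega,y\ra$
is nondegenerate on every horizontal space of $P$. The set of fat vectors
is $Ad_G$--invariant, and $M$ is fat if and only if all nonzero vectors of
$\fh^\perp$ are. If $G$ is connected and $y$ is fat, then $\Omega_y^m$
orients $B$, and by Weinstein's theorem some rational characteristic
number of $P$ is nonzero.

A connection metric on the sphere bundle $S(E)$ of a vector bundle is
given by a metric connection on $E$. It is fat if and only if
\begin{equation}\label{e:R}
R(X,Y,u,v)=\la R^E(X,Y)u,v\ra
\end{equation}
is nondegenerate in $(X,Y)$ whenever $u,v$ are linearly independent.

\medskip

Let $A$ be a real endomorphism without real eigenvalues. Denote by $J(A)$
the complex structure which acts as $i$, respectively $-i$, on the
generalized eigenspaces for the eigenvalues in the upper, respectively
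lower, half plane. It is a real polynomial in $A$, depends continuously on
$A$, and satisfies $J(-A)=-J(A)$. No endomorphism on the segment from $A$
to $J(A)$ has a real eigenvalue. If $A$ is skew symmetric, then
$J(A)=A(-A^2)^{-1/2}$ is orthogonal and defines the same orientation as
the form $\la A\,\cdot,\cdot\ra$.

Now let $G$ be connected, $y$ fat, and $L\subset G$ a closed subgroup
fixing $y$. We omit pullbacks from the notation. Then $\Omega_y$ is a
nondegenerate $2$--form on the bundle $TB$ over $P/L$, and the above
construction makes this bundle into a complex vector bundle $W_y$. Since
$W_y\oplus\overline{W_y}\cong TB\otimes\C$, in rational cohomology we have
\begin{equation}\label{e:W}
c(W_y)\,c(\overline{W_y})=1-p_1(B)+p_2(B)-\cdots,\qquad c_m(W_y)=e(B).
\end{equation}
Moreover $W_{-y}=\overline{W_y}$. If $L$ is connected and of maximal rank,
then by \cite{Bo}
\begin{equation}\label{e:borel}
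H^*(P/L,\Q)=H^*(B,\Q)\otimes_{H^*(B_G,\Q)}H^*(B_L,\Q),
\end{equation}
and this is a free $H^*(B,\Q)$--module.

We also need a known fact about pairs of $2$--forms; compare \cite{BK}.

\begin{lemma}\label{l:spin}
Suppose that a real vector bundle carries $2$--forms $\omega_1,\omega_2$
all of whose nontrivial linear combinations are nondegenerate. Then it is
spin.
\end{lemma}

\begin{proof}
Write $\omega_2=\omega_1(A\,\cdot,\cdot)$. Then $A$ has no real
eigenvalues and is selfadjoint with respect to $\omega_1$. Hence $J=J(A)$
is selfadjoint as well, and $\omega_1-i\,\omega_1(J\cdot,\cdot)$ is a
nondegenerate complex bilinear $2$--form. Its top power trivializes the
complex determinant bundle, so $c_1=0$ and $w_2=0$.
\end{proof}

\section{Obstructions on the base}

Let $G$ be connected, with maximal torus $T$ and $\ft$ its Lie algebra.
Write $\tau\in K(B)$ for the class of $TB\otimes\C$. Only a small amount
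of fatness is needed for the conclusions of Theorem~\ref{t:base}.

\begin{proposition}\label{p:path}
If some path of fat vectors in $\ft$ joins a vector $y$ to $-y$, then
$\dim B=4k$, $\chi(B)=\kappa_k[B]$ and $\tau\in2K(B)$. If all nonzero
vectors of an $r$--dimensional subspace of $\ft$ are fat, then
$\tau\in2^{[r/2]}K(B)$.
\end{proposition}

\begin{proof}
Over $P/T$ the path deforms the complex structure of $W_y$ into its
negative. The two define the same orientation, so $m=2k$ is even, and
$W_y\cong\overline{W_y}$. By \eqref{e:W} we get
$c(W_y)=1+\kappa_1+\kappa_2+\cdots$, and hence $e(B)=\kappa_k$ in
$H^*(P/T,\Q)$. By \eqref{e:borel} the same holds on $B$. We also get
$\tau=2[W_y]$ in $K(P/T)$. The map $K(B)=K_G(P)\to K_T(P)=K(P/T)$ has an
additive left inverse \cite[\S4]{At2}, so $\tau\in2K(B)$.

For the second claim, write $\Omega_y=\la A_y\cdot,\cdot\ra$ over $P/T$
for $y$ in the subspace. The endomorphism $s+A_y$ is linear in
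$(s,y)\in\R^{r+1}$ and invertible for $(s,y)\ne0$. It thus defines an
isomorphism $TB\otimes\eta\cong TB$ over $P/T\times\RP^r$, where $\eta$ is
the tautological line bundle. Now $\eta_\C-1$ generates
$\tilde K(\RP^r)=\Z/2^{[r/2]}$, and
$K(P/T)\otimes K(\RP^r)\to K(P/T\times\RP^r)$ is injective by the
K\"unneth theorem; see \cite[\S2.7]{At1}. Therefore
$\tau\otimes(\eta_\C-1)=0$ means that $\tau$ is divisible by $2^{[r/2]}$
in $K(P/T)$, and hence in $K(B)$.
\end{proof}

To produce such a path we use the Weyl group. The {\it type} of $y\in\fg$
is the unique point of its adjoint orbit in a fixed closed Weyl chamber.
It depends continuously on $y$.

\begin{lemma}\label{l:walls}
Suppose that $\dim\fh^\perp\ge2$ and that each wall of the chamber
contains the type of a nonzero vector in $\fh^\perp$. Then
$\ft\cap Ad_G(\fh^\perp\setminus0)$ is path connected.
\end{lemma}

\begin{proof}
The set $D$ of types of nonzero vectors in $\fh^\perp$ is path connected,
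and the set in question is the union of its images under the Weyl group.
By assumption $D$ meets $sD$ for each simple reflection $s$, and these
reflections generate the Weyl group.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{t:base}:}
The assumption on $H$ implies $\dim\fh^\perp\ge2$. If $\fh^\perp$ contains
two independent commuting vectors, we conjugate their span into $\ft$ and
apply Proposition~\ref{p:path}. This proposition also gives the statement
on principal bundles.

Otherwise the normal homogeneous metric on $G/H$ has positive curvature.
Such spaces were classified by Berger and Wilking. By Tables A and B of
\cite{WZ} and the remarks following Table A, the pair $(\fg,\fh)$ belongs
to one of the following:
\begin{enumerate}
\item[i)] a rank one symmetric pair, $G_2/SU(3)$, or $Spin(7)/G_2$;
\item[ii)] a transitive action on $\Sp^3$;
\item[iii)] a space $G'/H'$ in the table below, with
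$\fg=\fg'\oplus\fl$, $\fh\cap\fg'=\fh'$, $\fg'+\fh=\fg$, and $\fl$ equal
to $0$, $\R$ or $\mathfrak{su}(2)$.
\end{enumerate}
In i) the isotropy group is transitive on lines, so our assumptions leave
only iii). The table lists two types which occur in $\fh'^\perp\subset\fg'$.
$$
\begin{array}{lll}
G'/H'&\multicolumn{2}{c}{\text{types}}\\ \hline
SU(n)/SU(n-1),\ n\ge3&(n-1,-1,\dots,-1)&(1,\dots,1,1-n)\\
Sp(n)/Sp(n-1),\ n\ge2&(1,0,\dots,0)&(1,1,0,\dots,0)\\
Sp(n)/Sp(n-1)U(1),\ n\ge2&(1,0,\dots,0)&(1,1,0,\dots,0)\\
Spin(9)/Spin(7)&(1,0,0,0)&(1,1,1,1)\\
SU(5)/Sp(2)S^1&(1,0,0,0,-1)&(1,1,0,-1,-1)\\
SU(3)/S^1_{1,1}&(2,-1,-1)&(1,1,-2)\\
Sp(2)/Sp(1)_{\max}&(1,0)&(1,1)
\end{array}
$$
For the first row take $\pm i\,{\rm diag}(n-1,-1,\dots,-1)$. For the next
two take ${\rm diag}(j,0,\dots,0)$ and $E_{12}-E_{21}$. For the fourth use
the complement of $\mathfrak{so}(8)$ in $\mathfrak{so}(9)$, and that of
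$\mathfrak{spin}(7)$ in $\mathfrak{so}(8)$, which consists of the
multiplications by imaginary octonions. For the fifth use the complements
of $\mathfrak u(4)$ in $\mathfrak{su}(5)$ and of $\mathfrak{sp}(2)$ in
$\mathfrak{su}(4)$. For the sixth take the matrix with zero diagonal and
all other entries equal to $i$, and its negative.

In the last row $\fh'^\perp$ has codimension three. It therefore meets the
four dimensional space of off-diagonal matrices, whose elements have type
a multiple of $(1,1)$. Next, regard $\C^4$ as the space of cubic forms in
$a,b$, with its quaternionic structure $j$, and put $v=a^3+b^3$. Then
$\fh'v$ lies in the complex span of $a^3-b^3$, $a^2b$ and $ab^2$, which is
orthogonal to $v$. Hence the element of $\mathfrak{sp}(2)$ that acts as
$i$ on $v$, as $-i$ on $jv$, and as zero on their orthogonal complement
lies in $\fh'^\perp$. It has type $(1,0)$.

In each row, every wall of the chamber of $\fg'$ contains one of the two
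types. The orthogonal projection of $\fh^\perp$ to $\fg'$ is the
orthogonal complement of $\fh\cap\fg'$ in $\fg'$, that is, $\fh'^\perp$.
So the hypothesis of Lemma~\ref{l:walls} holds for the walls coming from
$\fg'$. If $\fl=\mathfrak{su}(2)$ there is one more wall. It is met too,
because $\dim\fh^\perp>3$ and so some nonzero vector in $\fh^\perp$ has no
component in $\fl$. Thus $\ft\cap Ad_G(\fh^\perp\setminus0)$ is path
connected. It is invariant under $y\mapsto-y$ and consists of fat vectors,
so Proposition~\ref{p:path} applies. \qed

\section{First applications}

\noindent{\bf Proof of Corollary~\ref{c:cross}:}
We can take $G$ connected. If $H$ is transitive on the lines in
$\fh^\perp$, then the fiber is two-point homogeneous, and hence a circle
or a rank one symmetric space \cite{Wa}. So it suffices to show that, when
$4$ divides $\dim B$, one of the conclusions of Theorem~\ref{t:base}
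fails.

For $\Sp^{4k}$ we have $\chi=2$ and $\kappa_k=0$. For $\OP^2$ we have
$\chi=3$ and $p=1+6u+39u^2$, with $u$ a generator of $H^8$ \cite{BH}, so
that $\kappa_4=15u^2$. For $\CP^m$ with $m$ even, let $\lambda=1+z$ be the
Hopf line bundle. Then in $K(\CP^m)=\Z[z]/(z^{m+1})$,
\begin{equation}\label{e:tcp}
\tau=(m+1)(\lambda+\lambda^{-1})-2=2m+(m+1)(z^2-z^3+\cdots),
\end{equation}
which is not divisible by $2$. For $\HP^k$ with $k\ge2$, let $\gamma=2+z$
be the tautological bundle. Then $K(\HP^k)=\Z[z]/(z^{k+1})$ and
$\tau=(2k+2)\gamma-\gamma^2\equiv z^2\not\equiv0\bmod2$. \qed

\bigskip

\noindent{\bf Proof of Corollary~\ref{c:betti}:}
By \eqref{e:rh} we have $n\le3$. Since $n\geq2$, the forms $\Omega_y^m$,
$y\ne0$, all define the same orientation. Split
$H^m(B,\R)=H^+\oplus H^-$ into a positive and a negative definite subspace
for the intersection form. The class $[\Omega_y]^{m/2}$ has positive
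square, so its component in $H^+$ is nonzero. This component is an odd
function of $y\in\Sp^{n-1}$, and the Borsuk--Ulam theorem gives
$\dim H^+\ge n$. If the signature is not positive, then $b_m\ge2n$. If it
is positive, then it is at least $16>2n$. Indeed, $B$ is spin by
Lemma~\ref{l:spin}, and the signature of a closed spin manifold of
dimension $4\bmod8$ is divisible by $16$ \cite{Oc}.

Equality holds for $T^4$ with its three constant selfdual forms. It also
holds for the Kodaira--Thurston nilmanifold, which has $b_2=4$ and a
coframe with $de^1=de^2=de^3=0$, $de^4=e^{12}$. Here one takes multiples
of $e^{13}+e^{42}$ and $e^{14}+e^{23}$ with integral periods. \qed

\section{Fat sphere bundles}

\subsection{$\Sp^7$--bundles over $8$--manifolds}

Let $E\to B^8$ be as in Theorem~\ref{t:spinor}, and $R$ as in \eqref{e:R}.
For nonzero $X\in T_bB$ and $u\in E_b$, fatness says that the pairing
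$(Y,v)\mapsto R(X,Y,u,v)$ on $X^\perp\times u^\perp$ has no kernel in
$u^\perp$. Both spaces have dimension seven, so the pairing is
nondegenerate. This has two consequences.

First, $R(X,Y,\cdot,\cdot)$ is nondegenerate for independent $X,Y$. Our
hypothesis on $R$ is thus {\it symmetric in $TB$ and $E$}. The lemmas
below use nothing else about these two bundles, so they remain true when
the bundles are interchanged. We orient $TB$ by $R(\cdot,\cdot,u,v)^4$ and
$E$ by $R(X,Y,\cdot,\cdot)^4$.

Second, the formula
$$
\la\Phi_{X,u}Y,v\ra=\la X,Y\ra\la u,v\ra+R(X,Y,u,v)
$$
defines an isomorphism $\Phi_{X,u}\colon T_bB\to E_b$ which is bilinear in
$(X,u)$. Interchanging the two bundles replaces it by its transpose. Let
$B_0$ be the complement in $B$ of the interior of a disc $D$. It has the
homotopy type of a $7$--complex, so every bundle of rank eight has a unit
section over $B_0$. Hence $\Phi$ gives $E|_{B_0}\cong TB|_{B_0}$, and both
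bundles have the same class $p_1$. We write $e,p_2,\kappa$ for the
rational classes $e,p_2,\kappa_2$ of $TB$, and $e',p_2',\kappa'$ for those
of $E$.

For a map $g\colon\Sp^7\to GL(8,\R)$, let $\deg g\in\Z$ be its stable
class in $\pi_7(O)\cong\pi_7(U)\cong\Z$. It does not change if $g$ is
multiplied by a constant matrix, and $\deg g^t=-\deg g$. Left and right
multiplication by unit octonions have degree $\pm1$ \cite{ABS}. We orient
$\Oc$ by the complex structures given by left multiplication with
imaginary units. The next lemma is essentially Buchanan's homotopy
classification of real division algebras \cite{Bu}. We prove it in order
to keep track of orientations.

\begin{lemma}\label{l:div}
Let $U,V$ be Euclidean spaces of dimension $8$, and let
$v\mapsto L_v\in{\rm End}(V)$ be a linear map on $U$ such that $L_v$ is
invertible for $v\ne0$ and $L_u=I$ for some unit vector $u$. For $v$ in
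the unit sphere $\Sp^6\subset u^\perp$ put $J_v=J(L_v)$, and orient $V$ by
these complex structures.
\begin{enumerate}
\item[a)] For $0\neq X\in V$, the map $\Sp^6\to(V/\R X)\setminus0$,
$v\mapsto J_vX$, has degree $\pm1$.
\item[b)] Given an orientation preserving isometry $V\cong\Oc$, there is
an isometry $U\cong\Oc$ under which $L\colon\Sp^7\to GL(V)$ is homotopic
to left multiplication.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\in\Sp^6$ and $t\in\R$ the map $L_v-t=L_{v-tu}$ is invertible. So
$J_v$ is defined, and $N^s_v=(1-s)L_v+sJ_v$ has no real eigenvalue for
$0\le s\le1$. Therefore $v\mapsto N^s_vX$ deforms the map in a) into the
restriction of a linear isomorphism $u^\perp\to V/\R X$.

The space of complex structures defining the orientation of $V$
deformation retracts to $SO(8)/U(4)$. The map $J\mapsto JX$ fibers this
space over $\Sp^6$ with fiber $SO(6)/U(3)=\CP^3$, and hence induces an
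isomorphism on $\pi_6$. Apply a) both to $L$ and to left multiplication in
$\Oc$. We can then choose an isometry $U\cong\Oc$ with $u\mapsto1$ for
which the two degrees agree, so that $v\mapsto J_v$ is homotopic to left
multiplication through complex structures. Altogether, $L|_{\Sp^6}$ is
homotopic to left multiplication through families $N_v$ without real
eigenvalues. Such a homotopy extends to $\Sp^7$ by
$\cos\theta\,u+\sin\theta\,v\mapsto\cos\theta\,I+\sin\theta\,N_v$, for
$0\le\theta\le\pi$.
\end{proof}

After multiplication by a constant matrix, the lemma shows that {\it
every} linear map $\R^8\to{\rm End}(\R^8)$ with invertible values away
from the origin has degree $\pm1$.

\begin{lemma}\label{l:clutch}
We have $\kappa'-\kappa=\pm3(e'-e)$.
\end{lemma}

\begin{proof}
Work first at a point $b$, and fix a unit vector $u\in E_b$. We claim that
the degree of $X\mapsto\Phi^t_{X,u}$ on the oriented unit sphere of $T_bB$
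equals the degree $\delta=\pm1$ of right multiplication in $\Oc$.

Apply Lemma~\ref{l:div} with $U=E_b$, $V=T_bB$ and $L_vX=\Phi^t_{X,u}v$.
For $v\perp u$, the endomorphism $L_v$ represents $R(\cdot,\cdot,u,v)$, so
the orientation in that lemma is the one chosen for $TB$. With the
identifications in b), the maps $(X,v)\mapsto\Phi_{X,u}^tv$ and
$(X,v)\mapsto vX$ from $\Sp^7\times\Sp^7$ to $\Oc\setminus0$ are
homotopic. Thus $X\mapsto\Phi^t_{X,u}$ and right multiplication are
homotopic as families of homotopy equivalences of $\Sp^7$. They therefore
have the same image under the $J$--homomorphism
$\pi_7(O)=\Z\to\pi_7^s=\Z/240$, which is onto \cite{Ad}. Both are linear
in $X$, so both have degree $\pm1$. As $1\not\equiv-1\bmod240$, the claim
follows.

Transposing, we see that $X\mapsto\Phi_{X,u}$ has degree $-\delta$.
Interchanging $TB$ and $E$ in the claim, we see that $u\mapsto\Phi_{X,u}$
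has degree $\delta$.

Now choose unit sections $X,u$ over $B_0$, and oriented trivializations of
both bundles over $D$. On $\partial D$ the sections become maps to $\Sp^7$
of degrees $e[B]$ and $e'[B]$. Since $D$ is contractible, the map
$g=\Phi_{X,u}\colon\partial D\to GL(8,\R)$ has degree
$\delta\,(e'-e)[B]$. The class $(E-TB)\otimes\C$ comes from the element of
$K(B,B_0)=\tilde K(\Sp^8)$ defined by $g$, so its Chern character has
value $\pm\deg g$ on $[B]$. For the complexification of a real bundle,
$ch_4=(p_1^2-2p_2)/12$. Hence
$2(\kappa'-\kappa)=p_2'-p_2=\pm6(e'-e)$.
\end{proof}

\begin{lemma}\label{l:quadric}
Either $\kappa=e$, or else $e'=\pm\frac12(e-\kappa)$ and
$\kappa'=-\frac12(\kappa+3e)$.
\end{lemma}

\begin{proof}
Let $Q\to B$ be the bundle of oriented $2$--planes in $E$. Let $x\in H^2$
and $z\in H^6$ be the Euler classes of the tautological plane bundle and
of its orthogonal complement. By \eqref{e:borel}, $H^*(Q,\Q)$ is free over
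$H^*(B,\Q)$ with basis $1,x,\dots,x^6,z$, and the Whitney formula gives
$$
xz=e',\qquad z^2=-x^6+p_1x^4-p_2'x^2 .
$$
The forms $R(\cdot,\cdot,u,v)$ make $TB$ into a complex bundle $W$ over
$Q$. Reversing the orientation of the planes takes $W$ to $\overline W$
and changes the signs of $x$ and $z$. The Chern classes of $W$ therefore
satisfy
$$
c_1=ax,\qquad c_3=bx^3+cz+\beta x,\qquad c_4=e,
$$
with $a,b,c\in\Q$ and $\beta\in H^4(B,\Q)$.

To find $c$, restrict to the sphere $\Sp^6$ of planes $u\wedge v$ through
a fixed unit vector $u$. There $x=0$, and $z$ is the Euler class of
$T\Sp^6$. A fixed unit vector $X$ spans a trivial complex line in
$W|_{\Sp^6}$. Its complement $\{X,J_vX\}^\perp$ is the pullback of the
tangent bundle of the unit sphere in $X^\perp$ under $v\mapsto J_vX$. By
Lemma~\ref{l:div}\,a) we get $c_3[\Sp^6]=\pm2$, and hence $c=\pm1$.

The equations \eqref{e:W} read
\begin{equation}\label{e:three}
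2c_2=c_1^2-p_1,\qquad c_2^2-2c_1c_3+2e=p_2,\qquad c_3^2=2c_2e.
\end{equation}
If $a=0$, the first two give $\kappa=e$. Let $a\ne0$. Substitute the first
equation into the second and compare the coefficients of $x^4$, $x^2$ and
$1$. This gives
$$
b=a^3/8,\qquad\beta=-ap_1/4,\qquad ac\,e'=e-\kappa .
$$
As $\dim B=8$, the third equation in \eqref{e:three} becomes
$$
(b^2-1)x^6+(p_1+2b\beta)x^4+(\beta^2+2bc\,e'-p_2')x^2=a^2e\,x^2 .
$$
Thus $b=\pm1$ and $a=2b$, so that $e'=\pm\frac12(e-\kappa)$. Finally, the
coefficients of $x^2$ give $-2\kappa'+(e-\kappa)=4e$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{t:spinor}:}
Over the $2$--skeleton of $B$, the bundle $E$ has three orthonormal
sections $u,v_1,v_2$. Lemma~\ref{l:spin}, applied to the forms
$R(\cdot,\cdot,u,v_i)$, shows that $B$ is spin. The real half-spinor
bundles $S^\pm$ have weights $\frac12(\pm t_1\pm t_2\pm t_3\pm t_4)$, with
an even, respectively odd, number of minus signs. Computing with these
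weights gives, for suitable orientations,
\begin{equation}\label{e:spinor}
e(S^\pm)=\tfrac12(\pm e-\kappa),\qquad
\kappa_2(S^\pm)=-\tfrac12(\kappa\pm3e).
\end{equation}

We claim that $\kappa'=\kappa_2(S)$ and $e'=\pm e(S)$ for one of these two
bundles $S$. Apply Lemma~\ref{l:quadric} as it stands, and also with $TB$
and $E$ interchanged. If the second alternative holds in the first
application, take $S=S^+$. If it holds in the second application, then
$\epsilon e=\frac12(e'-\kappa')$ and $\kappa=-\frac12(\kappa'+3e')$ for
some sign $\epsilon$. Solving gives $e'=\frac12(\epsilon e-\kappa)$ and
$\kappa'=-\frac12(\kappa+3\epsilon e)$, so we take $S=S^\epsilon$. In the
remaining case $\kappa=e$ and $\kappa'=e'$. Lemma~\ref{l:clutch} then
forces $e'=e$, and \eqref{e:spinor} shows that we can take $S=S^-$.

Orient $S$ so that $e(S)=e'$. Over $B_0$, Clifford multiplication with a
unit section of the other half-spinor bundle gives $S\cong TB\cong E$. In
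particular $p_1(S)=p_1$, and hence $p_2(S)=p_2'$. Composing with the
reflection in a unit section if necessary, we can assume that this
isomorphism preserves orientations. The obstruction to extending it over
$D$ is an element of $\pi_7(SO(8))$. The corresponding bundle over $\Sp^8$
has as Euler and Pontrjagin numbers the differences of those of $E$ and
$S$, which are zero. These two numbers classify oriented bundles of rank
eight over $\Sp^8$ \cite{Sh}. So the obstruction vanishes, and
$E\cong S$. \qed

\medskip

If $B$ has constant nonzero curvature and $X,Y$ are orthonormal, the
curvature $R(X,Y)$ of $S^\pm$ is a nonzero multiple of Clifford
multiplication by $XY$, which is invertible. By the symmetry noted above,
$S^\pm$ is then fat, as asserted in the Introduction.

\subsection{Bundles over $\CP^m$}

Here we use a twisted version of the second part of
Proposition~\ref{p:path}. It is modeled on the Karoubi--Segal description
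of Clifford modules by $\Z_2$--equivariant $K$--theory; see
\cite[\S3]{CCV}.

\medskip

\noindent{\bf Proof of Theorem~\ref{t:cp}:}
Let $F\to M\to B=\CP^m$ be fat with $F$ simply connected. Then
$\dim F\ge2$, so $m$ is even by \eqref{e:rh}, and $TB$ is not spin on a
line $\CP^1$. Over this line $M$ has sections. By Lemma~\ref{l:spin}, for
no such section $s$ can $s^*\mathcal V$ have two independent sections.
Hence $\dim F\le3$. Being homogeneous, $F$ is then $\Sp^2$ or $\Sp^3$ with
a linear action, and $M=S(E)$ with $E$ oriented of rank three or four.
Moreover $w_2(E)\ne0$. Otherwise $E$ would be trivial on the line, and so
would $s^*\mathcal V$ for a constant section $s$.

If $E$ has rank three, put $N=B$ and $V=\R\oplus\Lambda^2E$, and note that
all elements of $\Lambda^2E\cong E$ are decomposable. If $E$ has rank
four, put $N=M$ and $V=E$, so that $V=\R\oplus\mathcal V$ over $N$. In
both cases $V$ is a bundle of rank four over $B$ with $w_2(V)\neq0$. Over
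$N$, each nonzero $(t,y)\in V$ defines an automorphism $t+A_y$ of $TB$,
which is linear in $(t,y)$. Choose a spin$^c$ structure on $V\to B$. Its
half-spinor bundles $\Sigma^\pm$ have complex rank two and odd first Chern
class.

Let $\Z_2$ act trivially on $N$ and by $-1$ on $V$, and let $\eta$ be its
sign representation. The action lifts to the spin$^c$ structure, with
spinor bundles $\Sigma^+$ and $\eta\Sigma^-$. By the equivariant Thom
isomorphism \cite{At2}, the kernel of
$$
K_{\Z_2}(N)=K(N)\oplus\eta K(N)\longrightarrow K_{\Z_2}(N\times_BS(V))
$$
is the ideal generated by $\Sigma^+-\eta\Sigma^-$. The automorphisms
$t+A_y$ show that $\tau-\eta\tau$ lies in this kernel. Writing
$\tau-\eta\tau=(\Sigma^+-\eta\Sigma^-)(\xi_1+\eta\xi_2)$, we find
$\tau=\Sigma^+\xi_1-\Sigma^-\xi_2$ in $K(N)$. If $N=M$, the Gysin sequence
and $K^1(B)=0$ give $K(N)=K(B)/(\Sigma^+-\Sigma^-)$. So in both cases
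$\tau$ lies in the ideal of $K(B)$ generated by $\Sigma^+$ and $\Sigma^-$.

Consider the ring homomorphism
$$
\varepsilon\colon K(B)=\Z[\lambda]/(\lambda-1)^{m+1}\to\Z/2^{m+1},
\qquad\varepsilon(\lambda)=-1 .
$$
It is invariant under conjugation. We have
$\Sigma^\pm\cong\overline{\Sigma^\pm}\otimes\det\Sigma^\pm$, and
$\det\Sigma^\pm$ is an odd power of $\lambda$. Hence
$2\varepsilon(\Sigma^\pm)=0$, and so $2\varepsilon(\tau)=0$. By
\eqref{e:tcp} this says that $2^{m+1}$ divides $4(m+2)$. For even $m$ this
happens only if $m=2$. \qed

\section{Fat bundles over spheres}

Over a sphere, the few cases left by Theorems~\ref{t:base} and
\ref{t:spinor} will be excluded by showing that \eqref{e:W} has no
rational solution.

\begin{lemma}\label{l:poly}
Let $m=4$ or $8$, and $0\ne\gamma\in\Q$. Then no $f\in\Q[t]$ satisfies
$f(t)f(-t)=1+\gamma^2t^{2m}$.
\end{lemma}

\begin{proof}
Otherwise $t^{2m}+\gamma^{-2}$ is reducible over $\Q$. Since
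$-\gamma^{-2}$ is not a square, Capelli's theorem \cite[VI, \S9]{La} gives
$\gamma^{-2}=4b^4$ with $b\in\Q$, and
$$
t^{2m}+4b^4=(t^m+2bt^{m/2}+2b^2)(t^m-2bt^{m/2}+2b^2).
$$
Each root has $2$--adic valuation $(1+2v_2(b))/m$, and hence degree at
least $m$ over $\Q$. So both factors are irreducible, and $f$ is a
multiple of one of them. Then $f$ is even and $1+\gamma^2t^{2m}=f^2$,
which is impossible because the left hand side has simple roots.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{t:spheres}:}
The bundles listed are fat, being associated to the Hopf connections.
Conversely, let $F=G/H\to M\to\Sp^n$ be fat and put $d=\dim F$. Then
$n=2m$ and we can take $G$ connected. If $d=1$, the curvature is a
symplectic form on the base, so $n=2$ and $M=\Sp^3/\Z_j$.

Let $d\ge2$, so that $4$ divides $n$. The bundle $P$ and its connection
then lift to every connected finite cover of $G$. By the proof of
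Corollary~\ref{c:cross}, $F$ is covered by $\Sp^3$ or is isometric to a
rank one symmetric space.

\smallskip
{\it The case $n=4$.} Here $d\le3$. We use the theorem of \cite{DR} that a
fat $\Sp^3$--bundle over $\Sp^4$ is the Hopf bundle. If $d=2$, we can take
$G=Sp(1)$, and all nonzero vectors in $\fg$ are fat. Thus $P=\Sp^7$ and
$M=\Sp^7/H$. If $d=3$, the universal cover $\tilde M$ is a fat
$\Sp^3$--bundle, hence the Hopf bundle, and $\fg$ is $\mathfrak{so}(4)$,
$\mathfrak u(2)$ or $\mathfrak{sp}(1)$. In the first case $F$ is $\Sp^3$
or $\RP^3$, and $M$ is $\Sp^7$ or $\RP^7$. In the other two cases there is
a homomorphism $Sp(1)\to G$ which is an isomorphism on $\pi_3$ and through
which $Sp(1)$ acts transitively on $F$. So $M=P'/L$ for an
$Sp(1)$--principal bundle $P'$ and a finite group $L$, and $P'=\tilde M$
is the Hopf bundle.

\smallskip
{\it The case $n\ge8$.} By Weinstein's theorem, one of the polynomial
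generators of $H^*(B_G,\Q)$ has degree $n$ and is nonzero on $P$. If $F$
is covered by $\Sp^3$, all generators have degree at most four, so this
case does not occur. Thus $F$ is symmetric, and we enlarge $G$ to the
identity component of its isometry group. Up to coverings, $G$ and the
largest degree of a generator are as follows:
$$
\begin{array}{c|ccccc}
\tilde F&\Sp^d,\ d\text{ even}&\Sp^d,\ d\text{ odd}&\CP^j&\HP^j&\OP^2\\ \hline
G&SO(d+1)&SO(d+1)&SU(j+1)&Sp(j+1)&F_4\\
\text{degree}&2d&2d-2&d+2&d+4&24
\end{array}
$$
In particular $n\le2d\le2\rho(n)-2$, which forces $n=8$ or $n=16$. If
$n=16$, then $d=8$ and $\tilde F=\Sp^8$. If $n=8$, then $\tilde F$ is
$\CP^3$ or $\Sp^d$ with $4\le d\le7$.

Suppose that $\tilde F=\Sp^7$. Then $M$ is the sphere bundle or the
projective bundle of a vector bundle $E$ as in Theorem~\ref{t:spinor}. So
$E$ is a half-spinor bundle of $\Sp^8$. By \eqref{e:spinor} it has
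$e=\pm1$ and $p_2=\pm6$, and thus is the Hopf bundle up to orientations.
Hence $M$ is $\Sp^{15}$ or $\RP^{15}$.

In each of the remaining cases, let $L$ be the centralizer of a nonzero
$y\in\fh^\perp$. We construct a homomorphism of graded rings
$$
\phi\colon H^*(P/L,\Q)\to\Q[t]/(t^{2m}),\qquad\deg t=2,
$$
which is nonzero on $H^n(\Sp^n,\Q)$. By \eqref{e:borel} it suffices to
define $\phi$ on $H^*(B_L)$ and on $H^*(\Sp^n)$, so that the two
definitions agree on $H^*(B_G)$.

For $G=SO(d+1)$ we have $L=SO(2)\times SO(d-1)$, and $(d,m)$ is $(4,4)$,
$(5,4)$, $(6,4)$ or $(8,8)$. Send the Euler class of the first factor to
$t$, and the total Pontrjagin class of the second to
$$
\frac{1-t^m}{1+t^2}=1-t^2+\cdots-t^{m-2}.
$$
When $d=5$, send the Euler class of the second factor to zero, which is
consistent with $p_2\mapsto0$. The total Pontrjagin class of $B_G$ then
goes to $1-t^m$, and its Euler class to zero. For $G=SU(4)$ we have $m=4$
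and $L=S(U(1)\times U(1)\times U(2))$. Send the total Chern classes of the
three factors to $1+t$, $1-t$ and $1+t^2$, so that the total Chern class
of $B_G$ goes to $1-t^4$. In both cases the generator $p_{m/2}$,
respectively $c_4$, is nonzero on $P$, and all other generators vanish on
$P$. We obtain $\phi$ by sending this nonzero class in $H^n(\Sp^n,\Q)$ to
$-t^m$.

Now $\phi(c(W_y))$ is represented by a rational polynomial $f$ of degree
$m$, with leading term $\phi(e(\Sp^n))=\gamma t^m\ne0$. The Pontrjagin
classes of $\Sp^n$ vanish, so \eqref{e:W} gives
$f(t)f(-t)\equiv1\bmod t^{2m}$. Thus $f(t)f(-t)=1+\gamma^2t^{2m}$,
contradicting Lemma~\ref{l:poly}. \qed

\section{Topological reduction}

A further obstruction is proposed in the conjecture from \cite{Zi} quoted
in \cite[\S5]{FZ}: the structure group of a fat principal bundle should
not reduce to a proper subgroup. Known facts about hyperbolic manifolds
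show that this fails unless the base is restricted.

\begin{proposition}
There is a fat $SO(3)$--principal bundle over a closed $4$--manifold whose
structure group reduces to $SO(2)$.
\end{proposition}

\begin{proof}
On an oriented hyperbolic $4$--manifold the Levi-Civita connection of
$\Lambda^+$ is fat \cite{Re,FP}. The Davis manifold is such a manifold,
with $\chi=26$ and $b_1=24$ \cite{RT}. Let $B$ be a connected double cover
of it. Then $\chi(B)=52$ and the signature $\sigma$ is zero. A unimodular
form of positive rank and signature zero has characteristic vectors whose
square is any given multiple of $8$, in particular $2\chi+3\sigma=104$. By
Wu's criterion $B$ has an almost complex structure compatible with its
orientation. Hence $\Lambda^+$ has a nowhere vanishing section.
\end{proof}

\end{document}
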